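\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\old}{\mathrm{old}}
\newcommand{\new}{\mathrm{new}}

\title{On the Effective Resistance in Critical Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the effective resistance of large critical percolation clusters in dimension two. For site percolation on the triangular lattice, we prove that the expected resistance across a box of side $n$, given that the box is crossed, is $O(n^{1.08})$. Earlier bounds came from the chemical distance and had exponent just below $4/3$; simulations give $0.98$. It follows that the spectral dimension of the incipient infinite cluster is at least $1.274$, and that random walk on this cluster leaves a ball of radius $n$ in expected time $o(n^3)$.
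\end{abstract}

\section{Introduction}
In this paper, we study the electrical resistance of critical site percolation clusters on the triangular lattice $\mathbb T$. A unit resistor is placed on each edge whose endpoints are both open. The effective resistance between two sets is at most their chemical (graph) distance, and it is the resistance that controls random walk on the cluster.

Let $\Lambda_n$ be an $n\times n$ rhombus of $\mathbb T$, and let $H_n$ be the event that it has an open left-right crossing. On $H_n$, let $S_n$ be the length of the shortest crossing and $R_n$ the effective resistance between the two sides. The lowest crossing has expected length of order $n^2\pi_3(n)=n^{4/3+o(1)}$, where $\pi_3$ is the three-arm probability. By building shortcuts around it, Damron, Hanson and Sosoe showed that the mean of $S_n$ is smaller than $n^2\pi_3(n)$ by a power of $\log n$ \cite{DHS2}, and later by a small power of $n$ \cite{DHS3}. Recently, \DJ ankovi\'c, Markering, Miller and Yuan constructed the scaling limits of both the distance and the resistance. Their results include the following.

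\begin{thm*}[{\cite[Corollaries 1.2--1.4]{DMMY}}]
There is a number $\beta$ such that $\EE[R_n\mid H_n]=n^{\beta+o(1)}$. For almost every realization of the incipient infinite cluster, the resistance from the origin to distance $n$ is $n^{\beta+o(1)}$. Simple random walk on it reaches distance $n$ in expected time $n^{d_w+o(1)}$, and is at the origin at time $2t$ with probability $t^{-d_s/2+o(1)}$, where
\begin{equation}\label{eqn: einstein}
d_w=\frac{91}{48}+\beta,\qquad d_s=\frac{91}{24\,d_w}.
\end{equation}
\end{thm*}

Alexander and Orbach \cite{AO} predicted that the spectral dimension $d_s$ is $4/3$ in every dimension. This is a theorem in high dimensions \cite{KN}. In the plane it amounts to $\beta=91/96\approx0.948$, whereas simulations give $\beta\approx0.983$ \cite{G}. The rigorous bounds recorded in \cite{DMMY} are $3/4\le\beta\le4/3$.

To our knowledge, all upper bounds on $\beta$ so far send the whole current along a single path. Such a bound cannot be smaller than the chemical distance exponent, which is numerically $1.131$ \cite{ZYDZ}. Our main result goes below this value.

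\begin{thm}\label{thm: main}
There is a constant $C$ such that for all $n$,
\[
\EE[R_n\mid H_n]\le Cn^{1.08}.
\]
\end{thm}

The proof does not use \cite{DMMY}. Combining the two theorems, we obtain:

\begin{cor}\label{cor: walk}
Almost surely, the resistance from the origin to distance $n$ in the incipient infinite cluster is at most $n^{1.08}$ for all large $n$. Moreover,
\[
d_w<2.976\qquad\text{and}\qquad d_s>1.274.
\]
\end{cor}

The bound $\beta\le 4/3$ gives $d_w\le3.230$ and $d_s\ge1.174$. The numerical values are $d_w\approx2.878$ and $d_s\approx1.317$.

\begin{remark}
We do not determine $\beta$, and we do not settle the Alexander--Orbach conjecture in the plane. Disproving it would require the lower bound $\beta>91/96$, and our method only gives upper bounds.
\end{remark}

\subsection{Overview of the paper}
In Section \ref{sec: flow} we construct a unit flow. The region above the lowest crossing contains a chain of \emph{pockets}, each bounded by two open arcs and filled with unexplored percolation. Exploring a pocket produces two disjoint chains of smaller pockets. We divide the current between them in the ratio $5:3$, and repeat. The result resembles the series-parallel models of the backbone used in physics \cite{ARC}, but it lives in the actual configuration.

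Dividing the current lowers the energy, while replacing a pocket by many smaller ones raises it. The balance between the two effects is Proposition \ref{prop: key}. In Section \ref{sec: estimate} we deduce Theorem \ref{thm: main} from that proposition. The difficulty is that pockets are rough, so a point can be much closer to one arc than to the other. We control such points by a four-arm estimate, and by occasionally moving the whole current away from the boundary.

Proposition \ref{prop: key} is proved in Section \ref{sec: limit}. In the scaling limit, pockets are complementary components of $\SLE_6$ curves. We measure them with an independent Liouville field. The conformal welding theorem of Ang, Holden and Sun \cite{AHS} then turns one exploration into an explicit integral operator in one variable, which can be bounded by hand.

The use of welding to study percolation exponents follows Nolin, Qian, Sun and Zhuang \cite{NQSZ}. Branching explorations of quantum disks appear in \cite{MSW}, and our return to Euclidean sizes is a first-moment form of the KPZ relation \cite{DS}.

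\subsection{Notation}
Under $\PP$, the sites of $\mathbb T$ are open or closed independently with probability $1/2$. Edges have length one. A \emph{face} is a closed triangle of $\mathbb T$; we identify it with its centre when we treat it as a point. The open Euclidean disc of radius $R$ about $z$ is $B(z,R)$. Constants $c,C$ may change from line to line, and $f\asymp g$ means $cf\le g\le Cf$. Throughout,
\begin{equation}\label{eqn: parameters}
p=\frac58,\quad q=\frac38,\quad \sigma=0.53,\quad \theta=\frac{1+\sigma}2,\quad
\alpha=2-\frac{5\theta-\theta^2}{3}=0.920075.
\end{equation}
We will prove Theorem \ref{thm: main} with the exponent $2-\alpha<1.08$.

\section{A flow above the lowest crossing}\label{sec: flow}

\subsection{Explorations}
A \emph{domain} is a union $D$ of faces bounded by a simple cycle of $\mathbb T$, with two distinct marked sites on this cycle, the \emph{terminals}. They cut $\partial D$ into two arcs, labelled \emph{old} and \emph{new}. For $z$ in the interior of $D$, let $r(z,D)$ be the conformal radius, let $h(z,D)$ be the harmonic measure of the old arc, and put $\omega=\min(h,1-h)$. By the estimates of Koebe and Beurling,
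\begin{equation}\label{eqn: beurling}
r\asymp\dist(z,\partial D),\quad\text{and both arcs come within distance $C\omega^{-2}r$ of $z$.}
\end{equation}

To \emph{explore} $D$, select an arc with at least two edges. Treat its non-terminal sites as closed and all other boundary sites as open, whatever their true states. The percolation exploration path joins the two bichromatic boundary edges. We call the union $\Gamma$ of the faces it visits the \emph{interface}, and the closures of the components of $D\setminus\Gamma$ the \emph{holes}. Given $\Gamma$, the sites interior to the holes are still independent and unbiased.

The faces of $\Gamma$ and the exterior of $D$ are connected to one another through edges. Hence each hole is bounded by a simple cycle and meets $\partial D$ in a connected set. This cycle is monochromatic in the colouring used for the exploration.

A hole that contains an edge of an arc is said to lie \emph{along} that arc. It is itself a domain: its old arc is its intersection with $\partial D$, and its new arc is the rest of its boundary, which lies on $\Gamma$. An edge of $\partial D$ that belongs to a face of $\Gamma$ is a \emph{link}. Thus each arc of $D$ is covered, from one terminal to the other, by a succession of links and holes.

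We use three standard facts about percolation.
\begin{enumerate}[(P1)]
\item For $1\le u\le v$, the probability that $B(z,v)\setminus B(z,u)$ is crossed by four disjoint monochromatic paths, not all of one colour, is at most $C(u/v)^{1.24}$. Indeed, the exponent is $5/4$ for every such sequence of colours \cite{SW,Nolin}.

\item There is an increasing function $\varepsilon(t)$, tending to $0$ as $t\to0$, with the following property. Suppose that one arc of a domain has harmonic measure at most $t$ from a face $z$. Then, with probability at least $1-\varepsilon(t)$, the face $z$ lies in a hole along the other arc, and the new arc of this hole has harmonic measure at most $\varepsilon(t)$ from $z$.

This is the conformal form of the Russo--Seymour--Welsh estimate \cite[Sections 2 and 4]{KS}. The small arc is surrounded by a conformal half-annulus of large modulus. With high probability, the half-annulus contains a path that joins the large arc to itself and has the colour of that arc. The interface cannot pass this path.

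\item Suppose that $r(z_j,D_j)\to\infty$ and that $h(z_j,D_j)$ has a limit in $(0,1)$. Map $D_j$ conformally to the unit disc, sending $z_j$ to $0$ and the first terminal to $1$. Then the exploration paths converge in law to chordal $\SLE_6$, up to a reflection. See \cite{Smirnov,CN} and, for general sequences of domains, \cite{BCL,KS}.
\end{enumerate}

\subsection{Definition of the flow}
A domain is a \emph{pocket} if all its boundary sites are open. It is \emph{capped} if its old arc is open and the non-terminal sites of its new arc are closed.

Each domain $D$ in the construction receives a current $I(D)$, which it must carry from one terminal to the other. To \emph{send a current along an arc} is to put that current on each link of the arc and to assign it to each hole along the arc. The holes that receive a current are the \emph{children} of $D$. The rules are as follows.
\begin{enumerate}
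\item A capped domain is explored with its new arc closed, and $I(D)$ is sent along its old arc. Its children are pockets.
\item A pocket is explored with its old arc treated as closed. The holes along the new arc are then pockets, and the holes along the old arc are capped. There are two ways to continue.
\begin{enumerate}
\item In a \emph{splitting round}, we send $pI(D)$ along the new arc and $qI(D)$ along the old arc. We then apply rule 1 to the capped children.
\item In a \emph{plain round}, we send $I(D)$ along the new arc.
\end{enumerate}
\item If the arc to be treated as closed is a single edge, there is no exploration. We put all of $I(D)$ on that edge, which we also call a link.
\end{enumerate}
Each round turns a pocket into a family of pockets. A \emph{cycle} consists of two plain rounds followed by $N$ splitting rounds, where $N$ will be fixed in Proposition \ref{prop: key}. Cycles are repeated until no pocket is left. This happens eventually, since a child has fewer faces than its parent.

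To start, let $\Lambda_n^+$ be $\Lambda_n$ with one layer of sites added around it. Explore $\Lambda_n^+$, treating its bottom side as closed and its other three sides as open. On $H_n$, the top side lies in a single hole $D_*$. This hole is bounded below by the lowest crossing of $\Lambda_n$, extended by one edge at each end. We regard $D_*$ as capped, with this extended crossing as its old arc, and give it unit current. We apply rule 1 to $D_*$, and then run cycles. After removing the edges at the two terminals of $D_*$, we have a unit flow $i$ between the left and right sides of $\Lambda_n$, carried by edges with open endpoints.

The domains of the construction that contain a face $z$ form a decreasing sequence, its \emph{lineage}. Say that $z$ is \emph{charged} if one of its sides is a link of the last of these domains. In that case let $I(z)$ be the current of that domain, and otherwise put $I(z)=0$. Off $H_n$, we put $I(z)=0$ for all $z$.

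Every link of a domain is a side of one of its faces that belongs to no child. So if an edge $e$ separates the faces $z$ and $z'$, then $|i(e)|\le I(z)+I(z')$. By Thomson's principle,
\begin{equation}\label{eqn: thomson}
R_n\le\sum_e i(e)^2\le6\sum_zI(z)^2\qquad\text{on }H_n.
\end{equation}

We write $\PP_D$ and $\EE_D$ for the construction started from a pocket $D$ with unit current, at the beginning of a cycle. Time is counted in cycles. We also allow $D=\Lambda_n^+$, in which case the children of $D_*$ are the pockets at time $1$. A face $z$ is \emph{alive} at time $t$ if it lies in one of the pockets present at that time. We then write $I_t$, $r_t$ and $\omega_t$ for the current of this pocket and the values of $r$ and $\omega$ at $z$.

Given the past, the construction inside such a pocket $D'$ has law $\PP_{D'}$, with all currents multiplied by $I_t$. Along a lineage, currents do not increase, and one unit of time involves at most $2N+2$ explorations.

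\section{Estimate for $R_n$}\label{sec: estimate}
A \emph{Whitney square} of $D$ is a half-open dyadic square $S\subset D$ that is maximal subject to $\dist(S,\partial D)\ge10\,\mathrm{diam}\,S$. These squares partition the interior of $D$. If $D'\subset D$, each Whitney square of $D'$ lies in one of $D$.

On a Whitney square of side $s$ we have $r\asymp s$, and $\omega$ varies by a factor of at most $2$, by Harnack's inequality. If the square contains the centre of a face, then $s\ge c$ and it contains $\asymp s^2$ such centres. Sums over $z\in S$ run over these faces.

Given $\delta>0$, call a Whitney square \emph{good} if it contains a face with $\omega\ge\delta$. A face is \emph{good at time $t$} if it is alive and its Whitney square in the current pocket is good. Then $\omega_t\ge\delta/2$. If it is alive but not good, then $\omega_t<\delta$.

\begin{prop}\label{prop: key}
There is a choice of $N$ with the following property. For every small $\delta>0$ there is $C_\delta$, and for every $t\ge0$ there is $s_0(\delta,t)$, such that
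\[
\sum_{z\in S}\EE_D\big[I_t^2\,r_t^{-\alpha};\ z\text{ is good at time }t\big]\le C_\delta\,2^{-t}s^{2-\alpha}
\]
for every pocket $D$ and every good square $S$ of $D$ with side $s\ge s_0(\delta,t)$.
\end{prop}

The proposition is proved in Section \ref{sec: limit}. In this section we take it for granted, and fix $N$ accordingly.

\subsection{A four-arm estimate}
Let $D$ be a pocket or $\Lambda_n^+$, and let $R=\dist(z,\partial D)$. Write $\Gamma_1,\Gamma_2,\ldots$ for the successive interfaces explored in the lineage of $z$, starting from $D$. Let $\mathcal A_m(\rho)$ be the event that two of $\Gamma_1,\ldots,\Gamma_m$ come within distance $\rho$ of $z$. This event occurs in two situations.
\begin{enumerate}[({A}1)]
\item Suppose that, after at most $m$ explorations, the domain containing $z$ has both arcs within distance $\rho<R$ of $z$. Its new arc lies on the last interface. Inside $B(z,R)$, its old arc lies on earlier interfaces. So $\mathcal A_m(\rho)$ occurs.
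\item Suppose that $R>1$ and that $z$ is charged after at most $m$ explorations. Either $z$ belongs to the last interface and has a side on an earlier one, or rule 3 was used and $z$ contains a terminal. In both cases $\mathcal A_m(1)$ occurs.
\end{enumerate}

\begin{lma}\label{lma: arms}
There is an absolute constant $C$ such that for all $m\ge1$ and $\rho\ge1$,
\[
\PP_D(\mathcal A_m(\rho))\le C^m(\rho/R)^{6/5}.
\]
\end{lma}
\begin{proof}
We may assume that $\rho<R$. Suppose $\mathcal A_m(\rho)$ occurs. For $\rho<u\le R$, let $J(u)<K(u)$ be the indices of the first two interfaces that meet $B(z,u)$. Both are nonincreasing in $u$, so $(\rho,R]$ is a union of at most $2m$ intervals on which they are constant. Let $(u,v]$ be one of these intervals. We claim that the event in (P1) occurs, in the true configuration, between the radii $u+3$ and $v-3$.

The interfaces $\Gamma_J$ and $\Gamma_K$ come within distance $u$ of $z$, and no other interface with index below $K$ meets $B(z,v)$. In particular, the domain explored by $\Gamma_J$ contains this disc, so $\Gamma_J$ sees the true colours there. Let $D'$ be its hole containing $z$. The boundary of $D'$ is a monochromatic simple cycle that comes within distance $u$ of $z$ and leaves $B(z,v)$. It therefore supplies two disjoint arms. The sites of $\Gamma_J$ of the opposite colour supply a third.

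Now let $D''\subset D'$ be the domain explored by $\Gamma_K$. Its boundary sites in $B(z,v)$ lie on a single arc and are not terminals. If $K=J+1$, this is because $D'$ meets the boundary of its parent only outside the disc. If $K>J+1$, it is because the new arc of $D''$ lies on $\Gamma_{K-1}$. These boundary sites are thus all assigned the same colour. Within the disc, the sites of $\Gamma_K$ of the other colour are interior to $D''$. They supply a fourth arm, disjoint from the first three. This proves the claim.

Let $L=\lfloor\log_2(R/\rho)\rfloor$, and round the radii to numbers of the form $2^i\rho$. We obtain at most $2m$ disjoint four-arm annuli, which together span at least $L-Cm$ dyadic scales. The number of possible families of annuli is at most $\binom{L+1+4m}{4m}\le C^m2^{0.04L}$. By independence and (P1), each family has probability at most $C^m2^{-1.24L}$.
\end{proof}

\subsection{Faces close to one arc}
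For $j\ge1$, let $\mathcal N_j$ be the event that $z$ is alive but not good at each of the times $1,\ldots,j-1$. The purpose of the plain rounds is to make this event unlikely.

\begin{lma}\label{lma: excursion}
If $\delta$ is small enough, there is $C$ such that the following holds. Let $D$ be a pocket or $\Lambda_n^+$, let $z$ be a face of $D$, and let $j\ge1$. Then
\begin{align}
\EE_D\big[r_j^{-\alpha};\ \mathcal N_j,\ z\text{ is good at time }j\big]&\le C\,4^{-j}r(z,D)^{-\alpha},\label{eqn: return}\\
\PP_D\big(\mathcal N_j,\ z\text{ is charged between times }j-1\text{ and }j\big)&\le C\,4^{-j}r(z,D)^{-\alpha}.\label{eqn: charged}
\end{align}
\end{lma}
\begin{proof}
Suppose that $\omega<\delta$ at the beginning of a cycle. If the small arc is the new one, then by (P2) the face $z$ probably lies in a hole along the old arc. In a plain round, such a hole is not a child. If the small arc is the old one, then after the first plain round the new arc probably has harmonic measure at most $\varepsilon(\delta)$, and the previous case applies to the second plain round.

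Hence $z$ survives both rounds with probability at most $\eta:=\varepsilon(\delta)+\varepsilon(\varepsilon(\delta))$. It follows that $\PP_D(\mathcal N_j)\le\eta^{j-2}$.

Put $m=(2N+2)j$ and $R=\dist(z,\partial D)$. Take the geometric mean of the last bound and the bound in Lemma \ref{lma: arms}, with weights $1/6$ and $5/6$. If $\delta$ is small enough in terms of $N$, this gives
\begin{equation}\label{eqn: both}
\PP_D(\mathcal N_j\cap\mathcal A_m(\rho))\le\eta^{(j-2)/6}\,C^m\,\frac\rho R\le C_\delta\,4^{-j}\,\frac\rho R,\qquad \rho\ge1.
\end{equation}
For $\rho\ge R$, the same bound holds for $\PP_D(\mathcal N_j)$ alone. Since $\alpha<1$, inequality \eqref{eqn: charged} follows from (A2).

Suppose next that $z$ is good at time $j$ and that $r_j\le2^{-k}r(z,D)$. By \eqref{eqn: beurling}, both arcs are within distance $C_\delta2^{-k}R$ of $z$. By (A1) and \eqref{eqn: both}, the probability that this happens together with $\mathcal N_j$ is at most $C_\delta4^{-j}2^{-k}$. As $\sum_{k\ge0}2^{k\alpha}2^{-k}<\infty$, we obtain \eqref{eqn: return}.
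\end{proof}

For the rest of this section, $\delta$ is fixed as in the lemma. Constants may depend on $N$ and $\delta$.

\subsection{Summing over scales}
\begin{prop}\label{prop: square}
There is $C$ such that for every pocket $D$ and every good square $S$ of $D$ with side $s$,
\[
\sum_{z\in S}\EE_D[I(z)^2]\le Cs^{2-\alpha}.
\]
\end{prop}
\begin{proof}
Let $V(L)$ be the best constant in this inequality over all pockets and all good squares of side at most $L$. Since $I(z)\le1$, we have $V(L)\le CL^\alpha<\infty$.

Fix an integer $M\ge1$, to be chosen below, and let $s_0=\max_{t<M}s_0(\delta,t)$. Suppose that $s_0\le s\le L$. For $z\in S$, let $\tau=\tau(z)$ be the first time $t\ge M$ at which $z$ is good.

On $\{\tau<\infty\}$, let $S'$ be the Whitney square containing $z$ at time $\tau$, and let $s'$ be its side. Whitney squares of successive pockets are nested. Hence $S'\subset S$, and all faces of $S'$ have the same value of $\tau$. Also $(s')^{2-\alpha}\le C\sum_{z\in S'}r_\tau^{-\alpha}$. Applying the definition of $V(L)$ to each such square, we get
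\begin{equation}\label{eqn: markov}
\sum_{z\in S}\EE_D[I(z)^2;\ \tau<\infty]\le CV(L)\sum_{z\in S}\EE_D[I_\tau^2r_\tau^{-\alpha};\ \tau<\infty].
\end{equation}

Decompose according to the last time $t<M$ at which $z$ is good. There is such a time, because $z$ is good at time $0$. Use $I_\tau\le I_t$, then \eqref{eqn: return} at time $t$ with $j=\tau-t$, and then Proposition \ref{prop: key}. The sum on the right of \eqref{eqn: markov} is at most
\[
C\sum_{t<M}2^{-t}s^{2-\alpha}\sum_{j\ge M-t}4^{-j}\le C\,2^{-M}s^{2-\alpha},
\]
with $C$ independent of $M$. The same decomposition, with \eqref{eqn: charged} in place of \eqref{eqn: return}, gives
\[
\sum_{z\in S}\EE_D[I(z)^2;\ \tau=\infty]\le C\sum_{t<M}2^{-t}s^{2-\alpha}\le Cs^{2-\alpha}.
\]

Now choose $M$ so large that \eqref{eqn: markov} is at most $\frac12V(L)s^{2-\alpha}$. Including the squares of side less than $s_0$, we find
\[
V(L)\le Cs_0^\alpha+C+\tfrac12V(L).
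\]
So $V(L)$ is bounded uniformly in $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Start from $D=\Lambda_n^+$, and let $\tau$ be the first time $t\ge1$ at which $z$ is good. As in \eqref{eqn: markov}, Proposition \ref{prop: square} gives
\[
\sum_z\EE[I(z)^2]\le\sum_z\PP(z\text{ is charged},\ \tau=\infty)+C\sum_z\EE[r_\tau^{-\alpha};\ \tau<\infty].
\]
By Lemma \ref{lma: excursion}, the right side is at most $C\sum_z\dist(z,\partial\Lambda_n^+)^{-\alpha}$. This is at most $Cn^{2-\alpha}$, because $\alpha<1$. The theorem follows from \eqref{eqn: thomson} and $\PP(H_n)=1/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: walk}]
We have shown that $\beta\le2-\alpha=1.079925$. Insert this into the theorem of \cite{DMMY} and into \eqref{eqn: einstein}.
\end{proof}

\section{The scaling limit}\label{sec: limit}
In this section, we prove Proposition \ref{prop: key}. The construction of Section \ref{sec: flow} has a continuum version, in simply connected domains with two marked boundary points. The interface is a chordal $\SLE_6$. The holes along an arc are the complementary components whose boundaries contain a nondegenerate subarc of it. Currents are assigned by the same rules, and distinct holes are explored independently.

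By conformal invariance, the quantity
\[
u_t(h)=\EE\big[I_t^2\,(r(z,D)/r_t)^{\alpha};\ z\text{ is alive at time }t,\ \omega_t\ge\delta/4\big]
\]
depends on $(D,z)$ only through $h=h(z,D)$.

\begin{lma}\label{lma: continuum}
There is a choice of $N$ such that for every small $\delta>0$ and all $t\ge0$,
\[
\int_{\delta/2}^{1-\delta/2}u_t(h)\,dh\le C_\delta\,2^{-t}.
\]
\end{lma}

We first deduce the proposition from this lemma. The proof of the lemma occupies Sections \ref{sec: disks}--\ref{sec: return}.

\subsection{Proof of Proposition \ref{prop: key}}
Fix $t$ and $\delta$. Choose a continuous function $\phi$ with $\mathbf 1_{[\delta/2,\infty)}\le\phi\le\mathbf 1_{[\delta/4,\infty)}$. Define
\[
X=I_t^2\,(r(z,D)/r_t)^\alpha\,\phi(\omega_t)
\]
if $z$ is alive at time $t$, and $X=0$ otherwise. Let $\tilde u_t(h)\le u_t(h)$ be the mean of $X$ in the continuum. We claim that on the lattice
\begin{equation}\label{eqn: converge}
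\EE_D[X]\to\tilde u_t(h)\quad\text{whenever}\quad r(z,D)\to\infty\ \text{ and }\ h(z,D)\to h\in(0,1).
\end{equation}

Consider the first exploration. By (P3), we may couple so that the paths converge almost surely after mapping to the unit disc. By Beurling's estimate, the images of the faces are uniformly small, so the interfaces converge in the Hausdorff metric.

The conformal radius of the hole containing $z$, divided by $r(z,D)$, then converges by Carath\'eodory's kernel theorem. So does the probability that Brownian motion from $z$ reaches a given arc before hitting the interface. This follows from Beurling's estimate and the fact that $\SLE_6$ meets the circle in a null set. There are now two cases.
\begin{itemize}
\item In the limit, $z$ lies in a hole along one of the arcs. Then the same is eventually true on the lattice, and the new values of $h$ converge in $(0,1)$. We can repeat the argument in that hole.
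\item In the limit, $z$ lies in no such hole. Then on the lattice either $z$ lies in no child, or its new value of $\omega$ tends to zero. By repeated use of (P2), the probability that $X\ne0$ tends to zero.
\end{itemize}
At most $(2N+2)t$ explorations are involved, so $X$ converges in law. By \eqref{eqn: beurling}, (A1) and Lemma \ref{lma: arms},
\[
\PP_D\big(\omega_t\ge\delta/4,\ r_t\le\eta\, r(z,D)\big)\le C_{\delta,t}\,\eta^{6/5}.
\]
Since $\alpha<6/5$, the variables $X$ are uniformly integrable. This proves \eqref{eqn: converge}. It follows that $\tilde u_t$ is continuous, and that the convergence is uniform for $h\in[\delta/2,1-\delta/2]$.

Let $S$ be a good square of side $s$. Map $D$ conformally by $\Phi$ onto the strip $\mathcal S=\mathbb R\times(0,\pi)$, with the old arc sent to the top, so that $h=\mathrm{Im}\,\Phi/\pi$. On $S$ we have $\omega\ge\delta/2$, and hence $c_\delta/s\le|\Phi'|\le C/s$. In particular, $\Phi(S)$ has bounded diameter. As $s\to\infty$, uniformly in $D$ and $S$,
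\[
\sum_{z\in S}\EE_D[X]\le C\int_S\tilde u_t(h(z,D))\,d^2z+o(s^2)\le C_\delta\,s^2\int_{\delta/2}^{1-\delta/2}u_t(h)\,dh+o(s^2).
\]
Since $r(z,D)\asymp s$ on $S$, the proposition follows from Lemma \ref{lma: continuum}. \qed

\subsection{Quantum disks}\label{sec: disks}
Let $\gamma=\sqrt{8/3}$ and $Q=\gamma/2+2/\gamma$. A quantum surface is a domain with a field $\psi$, modulo the coordinate changes $\psi\mapsto\psi\circ\varphi+Q\log|\varphi'|$. Its boundary arcs have quantum lengths, which are multiplied by $e^{\gamma c/2}$ when a constant $c$ is added to $\psi$.

Let $\cM(W)$ be the infinite measure on two-pointed quantum disks of weight $W$, and write $\cM=\cM(2)$. Let $\cM(W;\ell,\ell')$ be its disintegration over the lengths of the two arcs. We use the following results from \cite{AHS}.
\begin{enumerate}[(Q1)]
\item $\cM$ is the law of $\psi=\hat\psi+c$ on $\mathcal S$, marked at $\pm\infty$, where $c$ is sampled independently from $\frac\gamma2e^{-\gamma c/4}dc$. The field $\hat\psi$ is the sum of two independent parts. Its averages on vertical segments form a two-sided Brownian motion with variance $2$ and drift $-\gamma/4$ away from the origin, conditioned to stay negative. The remainder is the lateral part of a free-boundary Gaussian free field.

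\item Up to constant factors, the total masses of $\cM(2;\ell,\ell')$ and $\cM(4/3;\ell,\ell')$ are, respectively,
\[
(\ell+\ell')^{-5/2}\qquad\text{and}\qquad v(\ell,\ell'):=\frac{(\ell\ell')^{1/2}}{(\ell^{3/2}+\ell'^{3/2})^2}.
\]

\item A sample from $\cM(2/3)$ is a chain of beads. The beads form a Poisson process of intensity $du\otimes\cM$ on $[0,T]$, where $T$ is sampled from a multiple of Lebesgue measure.

\item (\cite[Theorem 2.2]{AHS}.) Cut a sample from $\cM(2;\ell,\ell')$ by an independent $\SLE_{8/3}(-2/3;-4/3)$. The law of the two pieces is a constant, independent of $\ell$ and $\ell'$, times
\[
\int_0^\infty\cM(4/3;\ell,m)\times\cM(2/3;m,\ell')\,dm.
\]
\end{enumerate}
By SLE duality \cite{Dub,IG1}, the outer boundary of a chordal $\SLE_6$ facing a given arc is an $\SLE_{8/3}(-2/3;-4/3)$, with the weight $-4/3$ on the side of that arc. So the beads in (Q4) are the holes along that arc.

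Let $\Xi\ge0$ be a function of a quantum surface with an old and a new arc, of lengths $\ell_\old$ and $\ell_\new$. We assume that $\Xi$ is unchanged by reflection and by exchange of the terminals. We also assume that it has \emph{degree $\theta$}, meaning that adding $c$ to the field multiplies it by $e^{\theta\gamma c/2}$. Define
\[
\widehat\Xi(\lambda,\mu)=\cM\big[e^{-\lambda\ell_\new-\mu\ell_\old}\,\Xi\big],\qquad G_\Xi(y)=\widehat\Xi(y^2,1).
\]
By (Q1), $\widehat\Xi$ is homogeneous of degree $\frac12-\theta=-\sigma/2$. Exchanging the roles of the two arcs therefore replaces $G_\Xi$ by $JG_\Xi$, where
\[
JG(y)=y^{-\sigma}G(1/y).
\]

Draw an independent $\SLE_6$ on the surface. Let $\Xi^\old$ be the mean, over the curve only, of the sum of $\Xi$ over the holes along the old arc. Define $\Xi^\new$ in the same way with the new arc. Both have degree $\theta$.

\begin{lma}\label{lma: operator}
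We have $G_{\Xi^\old}=AG_\Xi$ and $G_{\Xi^\new}=JAG_\Xi$, where
\[
AG(y)=\frac{3\sqrt3}{2\pi}\int_0^\infty\frac{x^3}{x^3+y^3}\,w(x)\,G(x)\,\frac{dx}x,\qquad
w(x)=\Big(\frac{x+x^2}{1+x+x^2}\Big)^2.
\]
\end{lma}
\begin{proof}
By (Q2), the Laplace exponent of the bead lengths is
\[
\kappa(\nu,\mu):=\cM\big[1-e^{-\nu\ell_\new-\mu\ell_\old}\big]=c\,\frac{\nu^{3/2}-\mu^{3/2}}{\nu-\mu}.
\]
By (Q3) and the Palm formula for a Poisson process, the integral of $e^{-\nu m-\mu\ell'}\sum_{\text{beads}}\Xi$ against $\cM(2/3)$ is
\[
c\int_0^\infty T\,\widehat\Xi(\nu,\mu)\,e^{-T\kappa(\nu,\mu)}\,dT=c\,\frac{\widehat\Xi(\nu,\mu)}{\kappa(\nu,\mu)^2}.
\]
Next, $v(\ell,m)=\frac{2}{3m}\,\partial_\ell\frac{\ell^{3/2}}{\ell^{3/2}+m^{3/2}}$. Integrating by parts and substituting $\nu=\lambda\ell/m$, we get
\[
\int_0^\infty e^{-\lambda\ell}v(\ell,m)\,d\ell=\frac23\int_0^\infty\frac{\nu^{3/2}}{\nu^{3/2}+\lambda^{3/2}}\,e^{-\nu m}\,d\nu.
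\]
Combining the last two formulas with (Q4) gives
\[
\widehat{\Xi^\old}(\lambda,\mu)=c\int_0^\infty\frac{\nu^{3/2}}{\nu^{3/2}+\lambda^{3/2}}\,\frac{\widehat\Xi(\nu,\mu)}{\kappa(\nu,\mu)^2}\,d\nu.
\]
Set $\mu=1$, $\lambda=y^2$ and $\nu=x^2$. This is the formula for $A$, with some constant $c_*$ in front.

The computation did not use the degree of $\Xi$, so we can find $c_*$ by taking $\Xi=\ell_\old$. Then $\Xi^\old=\Xi$, since the boundary length of a chain is the sum of those of its beads. Also $G_\Xi(x)=\partial_\mu\kappa(x^2,1)$ is a multiple of $(1+2x)/(1+x)^2$. Evaluating at $y=0$,
\[
1=c_*\int_0^\infty\frac{x(1+2x)}{(1+x+x^2)^2}\,dx=c_*\int_0^\infty\frac{dx}{1+x+x^2}=c_*\,\frac{2\pi}{3\sqrt3}.
\]
This proves the first identity. The second follows by exchanging the two arcs of the parent surface.
\end{proof}

In the energy, currents are squared. By the lemma, a plain round acts on $G_\Xi$ by the positive operator $JA$, and a splitting round acts by
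\[
K=p^2JA+q^2A^2.
\]

\subsection{A test function}
\begin{lma}\label{lma: test}
Let $G(y)=\min(1.02,\,y^{-\sigma})$. Then $KG\le0.997\,G$ and $JAG\le1.644\,G$.
\end{lma}
\begin{proof}
Put $a=1.644$ and $b=1.577$. We first show that
\begin{equation}\label{eqn: envelope}
AG(y)\le\min(b,\,ay^{-\sigma}).
\end{equation}
Since $w\le1$ and $G(x)\le x^{-\sigma}$,
\[
AG(y)\le\frac{3\sqrt3}{2\pi}\int_0^\infty\frac{x^{2-\sigma}}{x^3+y^3}\,dx=\frac{\sqrt3}{2\sin(\pi\sigma/3)}\,y^{-\sigma}\le ay^{-\sigma},
\]
because $\sin(\pi\sigma/3)>0.5269$.

For the other bound, write $P(x)=1+x+x^2$. Then $AG(y)\le AG(0)\le0.827\,(1.02\,I_1+I_2)$, where
\begin{align*}
I_1&=\int_0^1w(x)\,\frac{dx}x=\frac{\log3}2-\frac13+\frac\pi{18\sqrt3}<0.3168,\\
I_2&=\int_1^\infty w(x)\,x^{-\sigma}\,\frac{dx}x=\int_0^1\Big(1-\frac{x^2}{P(x)}\Big)^2x^{\sigma-1}\,dx.
\end{align*}
We expand the square in $I_2$. By the Cauchy--Schwarz inequality,
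\[
\int_0^1\frac{x^{1+\sigma}}{P(x)}\,dx\ge\frac{2.53^{-2}}{2.53^{-1}+3.53^{-1}+4.53^{-1}}>0.1737.
\]
Since $P(x)\ge3x$,
\[
\int_0^1\frac{x^{3+\sigma}}{P(x)^2}\,dx\le\frac1{9\cdot2.53}<0.0440.
\]
As $1/\sigma<1.8868$, we get $I_2<1.8868-0.3474+0.0440=1.5834$. Hence
\[
AG(0)<0.827\cdot1.9066<b,
\]
which proves \eqref{eqn: envelope}.

It follows from \eqref{eqn: envelope} that $AG\le aG$, and then that
\[
JAG\le\min(a,\,by^{-\sigma})\le aG,\qquad A^2G\le a\,AG\le\min(ab,\,a^2y^{-\sigma}).
\]
Finally,
\[
p^2a+q^2ab<1.007<0.997\cdot1.02,\qquad p^2b+q^2a^2<0.997.
\]
These two inequalities give $KG\le0.997\,G$.
\end{proof}

Choose $N$ so that $1.644^2\cdot0.997^N\le1/2$. The operator of one cycle then satisfies
\begin{equation}\label{eqn: cycle}
(JA)^2K^NG\le\tfrac12\,G.
\end{equation}

\subsection{Proof of Lemma \ref{lma: continuum}}\label{sec: return}
Let $\xi=\theta\gamma/2$. Consider the Gaussian multiplicative chaos
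\[
\mathfrak m_\psi(dz)=\lim_{\epsilon\to0}\epsilon^{\xi^2/2}e^{\xi\psi_\epsilon(z)}\,d^2z,
\]
where $\psi_\epsilon$ denotes the circle average; see \cite{DS,RV}. Under a coordinate change $\varphi$, this measure is multiplied by $|\varphi'|^{\xi Q-\xi^2/2-2}$. By \eqref{eqn: parameters},
\[
\xi Q-\frac{\xi^2}2=\frac{5\theta-\theta^2}3=2-\alpha.
\]
So the measure $r(z,D)^{-\alpha}\,\mathfrak m_\psi(dz)$ does not depend on the choice of coordinates, and
\[
\Xi=\int_D\mathbf 1_{\{\omega(z,D)\ge\delta/4\}}\,r(z,D)^{-\alpha}\,\mathfrak m_\psi(dz)
\]
is a function of the quantum surface. It has degree $\theta$.

We first check that $G_\Xi\le C_\delta G$. Integrating over $c$ in (Q1),
\[
\widehat\Xi(0,1)=\Gamma(\sigma/2)\,\EE\big[\Xi(\hat\psi)\,\ell_\old(\hat\psi)^{-\sigma/2}\big].
\]
The length $\ell_\old(\hat\psi)$ has all negative moments \cite{RV}. The variable $\Xi(\hat\psi)$ has a finite second moment, for the following reason. The set $\{\omega\ge\delta/4\}$ is a substrip at positive distance from $\partial\mathcal S$. On its pieces of unit length, the chaos of the lateral field has bounded second moment, since $\xi^2<2$. The vertical averages are negative and have negative drift, so the factor they contribute has $L^2$ norm decaying exponentially along the strip.

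Hence $\widehat\Xi(0,1)=\widehat\Xi(1,0)<\infty$. By monotonicity and homogeneity,
\[
G_\Xi(y)\le\min\big(\widehat\Xi(0,1),\ y^{-\sigma}\,\widehat\Xi(1,0)\big)\le C_\delta\,G(y).
\]

Now run $t$ cycles on $\mathcal S$, independently of the field. Let $\Xi_t$ be the mean, over the curves only, of $\sum I(D')^2\,\Xi(D')$, where the sum is over the pockets $D'$ at time $t$. By Lemma \ref{lma: operator} and \eqref{eqn: cycle},
\begin{equation}\label{eqn: upper}
G_{\Xi_t}(1)\le C_\delta\,2^{-t}.
\end{equation}

On the other hand, we can compute each $\Xi(D')$ in the coordinates of $\mathcal S$. Since the curves are independent of the field, Fubini's theorem gives
\begin{equation}\label{eqn: lower}
G_{\Xi_t}(1)=\int_{\mathcal S}u_t(\mathrm{Im}\,z/\pi)\,r(z,\mathcal S)^{-\alpha}\,\overline{\mathfrak m}(dz),
\end{equation}
where $\overline{\mathfrak m}(dz)=\cM\big[e^{-\ell_\old-\ell_\new}\,\mathfrak m_\psi(dz)\big]$.

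Let $z$ lie in the rectangle $[0,1]\times[\pi\delta/2,\pi(1-\delta/2)]$. By the Cameron--Martin theorem, weighting by $\mathfrak m_\psi(dz)$ shifts the lateral field by $\xi$ times its covariance with the point $z$. On $\partial\mathcal S$ this shift is at most $C_\delta$, so it increases the two lengths by at most a constant factor. Thus, on the rectangle, $\overline{\mathfrak m}$ has a density that is at least
\[
c_\delta\,\cM\big[e^{-C_\delta(\ell_\old+\ell_\new)}\,e^{\xi\psi_{\min}}\big]>0,
\]
where $\psi_{\min}$ is the smallest vertical average of $\psi$ over $[0,1]$.

The right side of \eqref{eqn: lower} is therefore at least $c_\delta\int_{\delta/2}^{1-\delta/2}u_t(h)\,dh$. Comparing with \eqref{eqn: upper} proves Lemma \ref{lma: continuum}, and completes the proof of Theorem \ref{thm: main}. \qed

\end{document}
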